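# Blackbox identity testing for depth-4 circuits with bounded top and bottom fanin: polynomial time over every field

Claude

*Autonomous unpublished manuscript*

**Abstract**

Consider a depth-4 circuit over a field $\mathbb F$ that adds $k$ products of $n$-variate polynomials, where each product has degree at most $d$ and each factor has degree at most $\delta$. For $\delta=1$, Saxena and Seshadhri gave a deterministic blackbox identity test running in time $\mathrm{poly}(nd^k)$ over any field, and asked whether their method has a depth-4 analogue. For $\delta\ge2$, polynomial time tests have so far been known only for $k\le3$, or for $\delta=2$ in characteristic zero.

We give a polynomial time blackbox test for all constants $k$ and $\delta$, over every field. It runs in time $\mathrm{poly}(n^{\delta^k}d^k)$, which for $\delta=1$ is the depth-3 bound. It applies to any polynomial in any number of such products, provided their transcendence degree is at most $k$. We also obtain polynomial time tests when the factors are sparse with bounded individual degree, or are sums of univariates.

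The main tool is an explicit linear reduction to $k$ variables that preserves the algebraic independence of products. Its analysis uses valuations. It needs no rank bound, no Sylvester–Gallai theorem and no Jacobian.

# 1 Introduction

In polynomial identity testing (PIT) one must decide whether an arithmetic circuit computes the zero polynomial. A *blackbox* test may only evaluate the circuit. A deterministic blackbox test therefore amounts to an explicit *hitting set*: a set of points on which no nonzero circuit of the class vanishes entirely. By a theorem of Agrawal & Vinay [AV08], small hitting sets for depth 4 would give quasi-polynomial ones for general circuits of low degree. This has drawn much attention to restricted depth-4 circuits.

A $\Sigma\Pi\Sigma\Pi(k,\delta,d,n)$ circuit has the form
$$C=T_1+\dots+T_k,\qquad T_i=\prod_j Q_{ij},$$
where the $Q_{ij}\in\mathbb F[x_1,\dots,x_n]$ have degree at most $\delta$ and each $T_i$ has degree at most $d$. The parameters $k$ and $\delta$ are the *top fanin* and the *bottom fanin*. The case $\delta=1$ is that of depth-3 circuits, for which Saxena & Seshadhri [SS12] gave a $\mathrm{poly}(nd^k)$ time test over every field. Our main result extends their theorem to all $\delta$. Throughout, $n,d\ge2$.

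**Theorem 1** *Over every field, $\Sigma\Pi\Sigma\Pi(k,\delta,d,n)$ circuits have a deterministic blackbox identity test running in time $\mathrm{poly}(n^{\delta^k}d^k)$.*

Table 1 places this among the earlier results. In it, $S$ is the circuit size, and "polynomial" refers to constant $k$ and $\delta$.

Table 1: Blackbox PIT for $\Sigma\Pi\Sigma\Pi(k,\delta,d,n)$ circuits

| Paper | $k$ | $\delta$ | Characteristic | Time |
|---|---|---|---|---|
| [SS12] | any | 1 | any | $\mathrm{poly}(nd^k)$ |
| [DDS21] | any | any | zero or large | $S^{O(\delta^2k\log S)}$ |
| [PS21] | 3 | 2 | zero | polynomial |
| [GOS25] | 3 | any | zero | polynomial |
| [GW25, Guo26] | 3 | any | any | polynomial |
| [GOSSS26] | any | 2 | zero | polynomial |
| This paper | any | any | any | $\mathrm{poly}(n^{\delta^k}d^k)$ |

To our knowledge, no polynomial time test was known for $(k,\delta)=(4,3)$ over $\mathbb Q$, or for $(k,\delta)=(4,2)$ over $\mathbb F_2$. Our gain is in the class of circuits. We do not lower the exponent $k$ at depth 3, and the bound of [DDS21], where it applies, is better than ours when $k$ and $\delta$ grow quickly with $S$.

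## 1.1 Variable reduction

The test of [SS12] rests on linear maps that reduce the number of variables to $k$ and keep nonzero depth-3 circuits nonzero. That paper closes by asking for such maps at depth 4. We construct them for bounded bottom fanin, and they preserve more than sums: no new algebraic relation appears among the products.

**Theorem 2** *Let $a_1,\dots,a_n\in\mathbb F$ be distinct. In time $\mathrm{poly}(n^{\delta^k},k)$ one can compute integers $0\le w_1,\dots,w_n<(2n)^{\delta^k}$ with the following property. Let $T_1,\dots,T_m$ be products of polynomials of degree at most $\delta$, and suppose that $\{T_1,\dots,T_m\}$ has transcendence degree at most $k$. Then the homomorphism*
$$\Psi_w:\mathbb F[x_1,\dots,x_n]\to\mathbb F[\beta,y_1,\dots,y_k],\qquad x_i\mapsto\beta^{w_i}\sum_{j=1}^k a_i^{\,j-1}y_j \tag{1}$$
*is injective on $\mathbb F[T_1,\dots,T_m]$.*

The number of factors in each $T_i$ plays no role here. Fixing $\beta$ to a field element makes $\Psi_w$ a linear map to $k$ variables. Among any $d(2n)^{\delta^k}$ values of $\beta$, at least one keeps a given nonzero $\Sigma\Pi\Sigma\Pi(k,\delta,d,n)$ circuit nonzero.

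**Remark:** As usual in blackbox testing, queries may lie in an extension of $\mathbb F$ when $\mathbb F$ is too small. We never need more field elements than the stated running time, so a suitable finite field can be found by exhaustive search. In characteristic zero we use integers, and all query points have bit length within the stated time bound. From now on $\mathbb F$ is assumed to be large enough.

Our hitting sets cover more than sums of $k$ products. For a class $\mathcal Q$ of $n$-variate polynomials, a *$(k,d)$-composition over $\mathcal Q$* is a polynomial $C=G(T_1,\dots,T_m)$ such that

- $m$ and the polynomial $G$ over $\mathbb F$ are arbitrary;
- each $T_i$ is a product of members of $\mathcal Q$;
- $\{T_1,\dots,T_m\}$ has transcendence degree at most $k$;
- $C$ and all the $T_i$ have degree at most $d$.

A sum of $k$ products of degree at most $d$ is the simplest example.

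**Theorem 3** *Over every field, the $(k,d)$-compositions over $\mathcal Q$ have a hitting set of the following size, constructible in time polynomial in that size.*

*(a) $d(2n)^{\delta^k}(d+1)^k$, if $\mathcal Q$ consists of the polynomials of degree at most $\delta$.*

*(b) $(nd)^{O(k)}(2ks)^{O((k\delta)^k)}$, if $\mathcal Q$ consists of the polynomials with at most $s$ monomials and degree at most $\delta$ in each variable.*

*(c) $(nd+1)^{4k}$, if $\mathcal Q$ consists of the sums of univariates $q_1(x_1)+\dots+q_n(x_n)$.*

Part (a) contains Theorem 1.

## 1.2 History

Work on bounded top fanin began at depth 3, with the rank bounds of Dvir & Shpilka [DS07] and the whitebox test of Kayal & Saxena [KS07]. Karnin & Shpilka [KS11] turned rank bounds into blackbox tests, using the Vandermonde maps of Gabizon & Raz [GR08]. Constant rank bounds fail in positive characteristic [KS07], and [SS12] was the first blackbox test to do without them.

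Beecken, Mittmann & Saxena [BMS13] and Gupta [Gup14] proposed to extend the rank approach to depth 4. That programme has been carried out in characteristic zero for $k=3$ [PS21, GOS25] and for $\delta=2$ [GOSSS26], by proving nonlinear Sylvester–Gallai theorems. We obtain the algorithm it was aiming for, but we do not prove its structural conjectures.

A second line of work uses algebraic independence. Maps that preserve transcendence degree, called *faithful*, were introduced in [BMS13], where Perron's theorem was used to construct them for low degree polynomials. Agrawal, Saha, Saptharishi & Saxena [ASSS16] constructed faithful maps for products of linear polynomials through the Jacobian criterion. This requires characteristic zero or large, a restriction that Theorem 3(a) removes. Dutta, Dwivedi & Saxena [DDS21] extended the Jacobian method to quasi-polynomial hitting sets, both for bounded bottom fanin and for sums of univariates. Their reduction ends in sums of powers, so the recent work [BLM+26] may offer another route to Theorem 3(c) in characteristic zero. For the factors in Theorem 3(b), polynomial time was known for sums of two products [BV22], and for sums of constantly many products that are themselves multilinear [SV18].

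The closest earlier work is geometric. Guo [Guo24] related depth-4 PIT to explicit Noether normalization. Guo & Wang [GW25] used orders of vanishing on a normalized curve in place of unique factorization, and settled $k=3$ in all characteristics when one product is squarefree. Guo [Guo26] then removed that assumption. Guo & Wang ask explicitly for a polynomial time test for all constant $k,\delta$ over arbitrary fields.

Two older ideas also lie behind our proof. Detecting transcendence degree by valuations goes back to Bieri & Groves [BG84]. Degenerating a variety by generic weights on the coordinates is standard; see for instance [KSZ92]. What we add is the use of a single valuation of high rank to pass from $k$ products to only $k$ of their factors.

## 1.3 Organization

Section 2 fixes notation and sketches the argument. Section 3 collects the known results we use. Section 4 proves Theorems 1, 2 and 3(a), and Section 5 proves the rest of Theorem 3. Two standard lemmas are proved in the appendices.

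# 2 Preliminaries and Intuition

We write $[n]=\{1,\dots,n\}$, $\mathbb F[x]=\mathbb F[x_1,\dots,x_n]$, and $x_I=(x_i)_{i\in I}$ for $I\subseteq[n]$. For an exponent vector $\gamma$ we put $|\gamma|=\sum_i\gamma_i$ and $w\cdot\gamma=\sum_iw_i\gamma_i$. An algebraic relation among given polynomials is a solution of a linear system in its coefficients. Hence algebraic independence is unaffected by extending the field of constants.

**Definition 4**

**[Terms and factors]** *A* term *is a product $T=c\prod_jQ_j$ with $c\in\mathbb F^*$ and nonconstant $Q_j\in\mathbb F[x]$. The $Q_j$ are its* factors*. They may repeat and need not be irreducible. Products equal to zero are discarded.*

**[Annihilators]** *Let $Q_1,\dots,Q_r\in\mathbb F[x]$, and let $I\subseteq[n]$ have size $n-r+1$. An* annihilator *of $(Q_1,\dots,Q_r;I)$ is a nonzero $A\in\mathbb F[z_1,\dots,z_r,x_I]$ with $A(Q_1,\dots,Q_r,x_I)=0$.*

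**[Separation]** *A vector $w\in\mathbb N^n$* separates *$A$ if the triples $(\alpha,|\gamma|,w\cdot\gamma)$ are pairwise distinct as $z^\alpha x^\gamma$ ranges over the monomials of $A$.*

## 2.1 Intuition and main ideas

This subsection is informal, and nothing later depends on it.

At depth 3, the nonzeroness of a circuit is certified by an ideal whose generators involve fewer than $k$ independent linear forms [SS12]. This breaks down for quadratic factors. Arbitrarily many independent quadratics $x_1\ell+x_2\ell'$ vanish on the same subspace $x_1=x_2=0$, so the factors relevant to a certificate need not lie in a small subalgebra.

We instead try to keep $T_1,\dots,T_k$ algebraically independent on a $k$-dimensional subspace $V$. This means that $V$ should meet the general fibre $\{T_1=\tau_1,\dots,T_k=\tau_k\}$. The fibre has codimension $k$, so the two do meet in projective space. The only danger is that they meet at infinity. In that case there are points of huge size $\theta$ that lie on the fibre and are relatively close to $V$.

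The $\tau_i$ are indeterminates, so we may give them unrelated orders of magnitude. Taking logarithms turns products into sums. If $\log|T_1|,\dots,\log|T_k|$ are linearly independent over $\mathbb Q$, then so are $\log|Q_1|,\dots,\log|Q_k|$ for some $k$ of the factors. *All other factors can now be forgotten.*

Now take $V$ to be the subspace parametrized by (1), and give $\beta$ one more unrelated magnitude. At a huge point near $V$, at least $n-k+1$ coordinates satisfy $|x_i|\approx|\beta|^{w_i}\theta$. These coordinates and $Q_1,\dots,Q_k$ are $n+1$ polynomials in $n$ variables, so they satisfy a relation, of degree at most $\delta^k$. For suitable weights $w$, the monomials of this relation have different magnitudes and cannot add up to zero. So $V$ does not meet the fibre at infinity.

Valuations make "order of magnitude" precise in every characteristic.

# 3 Necessary tools

## 3.1 Annihilators and faithful maps

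The following theorem holds over any field; see [Pło05, Theorem 1.1].

**Theorem 5 (Perron)** *Let $f_1,\dots,f_{N+1}$ be polynomials in $N$ variables over $\mathbb F$, of degrees $e_1,\dots,e_{N+1}\ge1$. There is a nonzero $A\in\mathbb F[z_1,\dots,z_{N+1}]$ with $A(f_1,\dots,f_{N+1})=0$ in which every monomial $z^\alpha$ satisfies $\sum_i\alpha_ie_i\le\prod_ie_i$.*

The next lemma, from [BMS13], is the reason to preserve algebraic independence.

**Lemma 6 (Faithful maps are injective)** *Let $T_1,\dots,T_r$ be a transcendence basis of $\{T_1,\dots,T_m\}\subset\mathbb F[x]$, and let $\Phi$ be an $\mathbb F$-algebra homomorphism defined on $\mathbb F[x]$. If $\Phi(T_1),\dots,\Phi(T_r)$ are algebraically independent over $\mathbb F$, then $\Phi$ is injective on $\mathbb F[T_1,\dots,T_m]$.*

**Proof.** A nonzero $C\in\mathbb F[T_1,\dots,T_m]$ satisfies a nontrivial relation $\sum_jc_j(T_1,\dots,T_r)C^j=0$ with polynomials $c_j$ over $\mathbb F$. After dividing by a power of $C$, we have $c_0\ne0$. If $\Phi(C)=0$, then $c_0(\Phi(T_1),\dots,\Phi(T_r))=0$, a contradiction. ∎

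When $r=0$, all the $T_i$ are constants and our theorems are trivial. We therefore assume $r\ge1$ below.

## 3.2 Valuations

A *valuation* of a field $K$ is a map $v:K\to\Gamma\cup\{\infty\}$, with $\Gamma$ a totally ordered abelian group, such that
$$v(f)=\infty\iff f=0,\qquad v(fg)=v(f)+v(g),\qquad v(f+g)\ge\min(v(f),v(g)).$$
Equality holds in the last relation when $v(f)\ne v(g)$. In particular, *a nonempty sum of nonzero elements with pairwise distinct values is nonzero.*

We call $v$ *trivial* on a subfield if it is $0$ on all nonzero elements of that subfield. Elements of $\Gamma$ are *independent* if they are linearly independent over $\mathbb Z$, or equivalently in the $\mathbb Q$-vector space $\Gamma\otimes\mathbb Q$.

We use three textbook facts. For (i) see [Bou89, Ch. VI, §1.3], for (ii) see [EP05, §3.1], and for (iii) see [AM69, Theorem 5.10].

**Theorem 7**

*(i) Let $B$ be a subring of a field $K$, and let $f\in K$ not be integral over $B$. Then $K$ has a valuation $u$ with $u\ge0$ on $B$ and $u(f)<0$. If $B$ is local, $u$ can be chosen positive on the maximal ideal of $B$.*

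*(ii) A valuation of a field extends to every extension field, with a possibly larger value group.*

*(iii) If a ring $S$ is integral over a subring $B$, then every prime ideal of $B$ is contained in a prime ideal of $S$.*

We also need the usual composition of valuations, in the following form. The proof is in Appendix A.

**Lemma 8 (Refining a valuation)** *Let $E\subseteq K$ be fields, and let $t_1,\dots,t_m\in K$ be algebraically independent over $E$. Let $u$ be a valuation of $K$ that is trivial on $E(t_1,\dots,t_m)$. Then $K$ has a valuation $v$ such that:*

*(i) $v$ is trivial on $E$;*

*(ii) $u(f)<u(g)$ implies $v(f)<v(g)$;*

*(iii) $v(t_1),\dots,v(t_m),v(\theta)$ are independent for every $\theta\in K^*$ with $u(\theta)\ne0$.*

## 3.3 The weighted Vandermonde transformation

Fix distinct $a_1,\dots,a_n\in\mathbb F$ and put $\lambda_i(y)=\sum_{j=1}^ka_i^{j-1}y_j$. For any $w\in\mathbb N^n$, Equation (1) defines a homomorphism $\Psi_w:x_i\mapsto\beta^{w_i}\lambda_i(y)$. By the Vandermonde determinant, *any $k$ of the $\lambda_i$ form an $\mathbb F$-basis of the linear forms in $y_1,\dots,y_k$.*

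Our weights come from a construction of Bose & Chowla [BC62], recalled in Appendix B.

**Lemma 9 (Weights)** *Given $D\ge1$, one can compute in time $\mathrm{poly}(n^D)$ integers $0\le w_1,\dots,w_n<(2n)^D$ such that $w\cdot\gamma\ne w\cdot\gamma'$ for all distinct $\gamma,\gamma'\in\mathbb N^n$ with $|\gamma|=|\gamma'|\le D$.*

# 4 Analysis

We first show that if a restriction makes independent polynomials dependent, then some valuation witnesses this. We then show that such a witness for the terms yields one for a few of their factors. Finally, we rule out the latter for $\Psi_w$.

## 4.1 From terms to factors

**Lemma 10 (Escape to infinity)** *Let $E$ be a field. Let $T_1,\dots,T_r\in E[x]$ be algebraically independent over $E$, and let $h_1,\dots,h_{n-r}\in E[x]$. Suppose that the ideal $\langle h_1,\dots,h_{n-r}\rangle$ of $E[x]$ contains a nonzero element of $E[T_1,\dots,T_r]$. Then $E(x)$ has a valuation $u$, trivial on $E(T_1,\dots,T_r)$, such that*
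$$u(h_j)\ge0\ \text{ for all } j,\qquad u(x_i)<0\ \text{ for some } i.$$
*If $T_1,\dots,T_r,h_1,\dots,h_{n-r}$ are algebraically independent over $E$, one can also require $u(h_j)>0$ for all $j$.*

**Proof.** Put $L=E(T_1,\dots,T_r)$ and $B=L[h_1,\dots,h_{n-r}]$. The field $E(x)$ has transcendence degree $n-r$ over $L$. A valuation that is nonnegative on $B$ is trivial on the field $L$, since it is nonnegative on both $f$ and $1/f$ for $f\in L^*$.

Suppose first that the $h_j$ are algebraically dependent over $L$. Then some $x_i$ is transcendental over the fraction field of $B$, and so is not integral over $B$. Theorem 7(i) gives $u$.

Suppose now that the $h_j$ are algebraically independent over $L$. This is the case in the last sentence of the lemma. Then $B$ is a polynomial ring over $L$, and the $h_j$ generate a maximal ideal of $B$. Let $B'\subseteq E(x)$ be the localization of $B$ at this ideal.

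Assume that every $x_i$ is integral over $B'$. Then $S=B'[x_1,\dots,x_n]$ is integral over $B'$, and by Theorem 7(iii) some prime ideal of $S$ contains all the $h_j$. Since $E[x]\subseteq S$, the hypothesis shows that this prime ideal contains a nonzero element of $L$. That element is a unit of $S$, which is impossible.

Hence some $x_i$ is not integral over $B'$. The local case of Theorem 7(i) gives $u$, with $u(h_j)>0$ for all $j$. ∎

The next lemma is the only place where we use that terms are products.

**Lemma 11 (Exchanging terms for factors)** *Let $K\supseteq\mathbb F(x)$ be a field with a valuation $v$ that is trivial on $\mathbb F$. Let $T_1,\dots,T_r$ be terms and $g_1,\dots,g_l\in K^*$, and suppose that $v(T_1),\dots,v(T_r),v(g_1),\dots,v(g_l)$ are independent. Then among the factors of these terms there are $Q_1,\dots,Q_r$ such that $v(Q_1),\dots,v(Q_r),v(g_1),\dots,v(g_l)$ are independent.*

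**Proof.** Work in the quotient of $\Gamma\otimes\mathbb Q$ by the span of $v(g_1),\dots,v(g_l)$. There the values $v(T_i)$ span a space of dimension $r$. Each $v(T_i)$ is the sum of the values of the factors of $T_i$. So the values of the factors span a space of dimension at least $r$, and we can pick $r$ independent ones. ∎

## 4.2 Variable reduction

Our main lemma reduces the faithfulness of $\Psi_w$ to conditions that each involve only $r$ factors.

**Lemma 12** *Let $T_1,\dots,T_r$ be algebraically independent terms, with $1\le r\le k$, and let $w\in\mathbb N^n$. Suppose that for every choice of $r$ factors $Q_1,\dots,Q_r$ of these terms and every $I\subseteq[n]$ of size $n-r+1$, the vector $w$ separates some annihilator of $(Q_1,\dots,Q_r;I)$. Then $\Psi_w(T_1),\dots,\Psi_w(T_r)$ are algebraically independent over $\mathbb F(\beta)$.*

**Proof.** An algebraic relation among the $\Psi_w(T_i)$ survives setting $y_{r+1},\dots,y_k$ to zero. So we may assume $k=r$. Note that $r\le n$. Put $E=\mathbb F(\beta)$, and extend $\Psi_w$ to an $E$-algebra homomorphism $E[x]\to E[y_1,\dots,y_r]$.

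*Step 1: adapted coordinates.* Since $\lambda_1,\dots,\lambda_r$ form a basis, there are unique linear forms $\eta_1,\dots,\eta_r\in E[x]$ with $\lambda_i(\eta)=\beta^{-w_i}x_i$ for $i\in[r]$. For $i\in[n]$ define $h_i=\beta^{-w_i}x_i-\lambda_i(\eta)$. Then $h_1=\dots=h_r=0$, and
$$x_i=\beta^{w_i}\bigl(\lambda_i(\eta)+h_i\bigr)\qquad\text{for all } i\in[n].\tag{2}$$
So the $n$ forms $\eta_1,\dots,\eta_r,h_{r+1},\dots,h_n$ are a basis of the linear forms of $E[x]$. The definitions give $\Psi_w(\eta_j)=y_j$ and $\Psi_w(h_i)=0$. Therefore
$$\ker\Psi_w=\langle h_{r+1},\dots,h_n\rangle.$$

*Step 2: a valuation.* Assume for contradiction that the $\Psi_w(T_i)$ are algebraically dependent over $E$. The $T_i$ are independent over $E$, so $\ker\Psi_w$ contains a nonzero element of $E[T_1,\dots,T_r]$. Lemma 10 gives a valuation $u$ of $E(x)$, trivial on $\mathbb F(\beta,T_1,\dots,T_r)$, with all $u(h_i)\ge0$ and some $u(x_i)<0$. By (2), some $\eta_j$ has $u(\eta_j)<0$.

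Apply Lemma 8 over the base field $\mathbb F$, with the algebraically independent elements $\beta,T_1,\dots,T_r$. This gives a valuation $v$ of $E(x)$ that is trivial on $\mathbb F$. Let $\theta$ be one of $\eta_1,\dots,\eta_r$ with the least $v$-value. By Lemma 8(ii), $\theta$ also has the least $u$-value among them. Thus $u(\theta)<0\le u(h_i)$, and Lemma 8(ii) gives
$$v(\theta)<v(h_i)\qquad\text{for all } i\in[n].\tag{3}$$
By Lemma 8(iii), the values $v(T_1),\dots,v(T_r),v(\beta),v(\theta)$ are independent. Lemma 11 now gives factors $Q_1,\dots,Q_r$ such that
$$v(Q_1),\dots,v(Q_r),\ v(\beta),\ v(\theta)\quad\text{are independent.}\tag{4}$$

*Step 3: the values of the variables.* Each $\lambda_i(\eta)$ is an $\mathbb F$-linear combination of $\eta_1,\dots,\eta_r$, so $v(\lambda_i(\eta))\ge v(\theta)$. This inequality is strict for at most $r-1$ indices $i$. Indeed, $\theta$ is an $\mathbb F$-linear combination of any $r$ of the $\lambda_i(\eta)$, so $r$ strict inequalities would give $v(\theta)>v(\theta)$.

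Choose a set $I$ of $n-r+1$ indices for which equality holds. By (2) and (3),
$$v(x_i)=w_i\,v(\beta)+v(\theta)\qquad\text{for all } i\in I.\tag{5}$$

*Step 4: no cancellation.* Let $A$ be an annihilator of $(Q_1,\dots,Q_r;I)$ that $w$ separates. A monomial $c\,z^\alpha x^\gamma$ of $A$, with $c\in\mathbb F^*$, contributes to $A(Q_1,\dots,Q_r,x_I)$ a nonzero summand. By (5), its value is
$$\sum_{j=1}^r\alpha_j\,v(Q_j)+|\gamma|\,v(\theta)+(w\cdot\gamma)\,v(\beta).$$
By (4), this value determines the triple $(\alpha,|\gamma|,w\cdot\gamma)$. Since $w$ separates $A$, the summands have pairwise distinct values. Hence $A(Q_1,\dots,Q_r,x_I)\ne0$, contradicting the choice of $A$. ∎

**Proof of Theorem 2.** Take $w$ from Lemma 9 with $D=\delta^k$. Renumber the terms so that $T_1,\dots,T_r$ is a transcendence basis, where $r\le k$.

Let $Q_1,\dots,Q_r$ be factors of these terms, and let $|I|=n-r+1$. Apply Theorem 5 to the $n+1$ polynomials $Q_1,\dots,Q_r$ and $x_i$ ($i\in I$). It gives an annihilator in which every monomial $z^\alpha x^\gamma$ has
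$$|\gamma|\le\prod_j\deg Q_j\le\delta^k.$$
By Lemma 9, $w$ separates this annihilator. So Lemma 12 applies, and Lemma 6 shows that $\Psi_w$ is injective on $\mathbb F[T_1,\dots,T_m]$. ∎

## 4.3 The final hitting set

Given $w\in\mathbb N^n$ with largest entry $W$, we build a set $\mathcal H(w)\subseteq\mathbb F^n$ as follows.

- Choose $X\subseteq\mathbb F$ with $dW+1$ elements.
- Choose $Y\subseteq\mathbb F$ with $d+1$ elements.
- For all $b\in X$ and $c\in Y^k$, put the point $\bigl(b^{w_1}\lambda_1(c),\dots,b^{w_n}\lambda_n(c)\bigr)$ into $\mathcal H(w)$.

**Lemma 13** *If $\deg C\le d$ and $\Psi_w(C)\ne0$, then $C$ is nonzero at some point of $\mathcal H(w)$.*

**Proof.** The polynomial $\Psi_w(C)$ has degree at most $dW$ in $\beta$ and at most $d$ in each $y_j$. A nonzero polynomial cannot vanish on a grid whose sides are larger than its individual degrees. So $\Psi_w(C)$ is nonzero at some $(b,c)\in X\times Y^k$. Its value there is the value of $C$ at the corresponding point of $\mathcal H(w)$. ∎

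**Proof of Theorems 3(a) and 1.** Take $w$ from Theorem 2. A nonzero $(k,d)$-composition $C$ lies in $\mathbb F[T_1,\dots,T_m]$, so $\Psi_w(C)\ne0$. By Lemma 13, $\mathcal H(w)$ is a hitting set. Since $W<(2n)^{\delta^k}$, it has at most $d(2n)^{\delta^k}(d+1)^k$ points, and they can be listed in time polynomial in this bound. Every $\Sigma\Pi\Sigma\Pi(k,\delta,d,n)$ circuit is such a composition, so Theorem 1 follows. ∎

For $\delta=1$ we may take $w_i=i$. The hitting set then has at most $(dn+1)(d+1)^k$ points, compared with $(dnk^2+1)(d+1)^k$ in [SS12].

# 5 Factors of large degree

## 5.1 Sparse factors of bounded individual degree

Lemma 12 makes no assumption on degrees. To apply it here, we show that the annihilators can be chosen sparse in $x_I$.

**Lemma 14** *Let $1\le r\le k$ and $D=(k\delta)^k$. Let $Q_1,\dots,Q_r$ be nonconstant polynomials, each with at most $s$ monomials and individual degrees at most $\delta$, and let $|I|=n-r+1$. Then $(Q_1,\dots,Q_r;I)$ has an annihilator whose monomials $z^\alpha x^\gamma$ involve at most $(ks+1)^D$ different vectors $\gamma$, all with entries at most $D\delta$.*

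**Proof.** Let $J=[n]\setminus I$, so $|J|=r-1$. Let $\mu_1,\dots,\mu_t$ be the distinct monomials in $x_I$ (possibly including $1$) that occur as the $x_I$-part of a monomial of some $Q_j$. Then $t\le ks$. Write $Q_j=\sum_lc_{jl}(x_J)\,\mu_l$. With new variables $\zeta_1,\dots,\zeta_t$, put
$$\widetilde Q_j(x_J,\zeta)=\sum_lc_{jl}(x_J)\,\zeta_l.$$
This polynomial is nonconstant and has degree at most $(r-1)\delta+1\le k\delta$.

Apply Theorem 5 to $\widetilde Q_1,\dots,\widetilde Q_r,\zeta_1,\dots,\zeta_t$, which are $r+t$ polynomials in $r-1+t$ variables. We get a nonzero $\widetilde A(z,\zeta)$ of degree at most $D$ with $\widetilde A(\widetilde Q,\zeta)=0$.

Substituting $\zeta=\mu$ might turn $\widetilde A$ into zero, so we expand around $\mu$:
$$\widetilde A(z,\mu+\zeta)=\sum_\kappa A_\kappa(z,x_I)\,\zeta^\kappa.$$
The left side is nonzero, because $\zeta\mapsto\mu+\zeta$ is an automorphism of $\mathbb F[z,x_I,\zeta]$. Choose $\kappa_0$ with $A_{\kappa_0}\ne0$ and $|\kappa_0|$ minimal. Replacing $\zeta$ by $\mu+\zeta$ in the identity $\widetilde A(\widetilde Q,\zeta)=0$ gives
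$$\sum_\kappa A_\kappa\bigl(\widetilde Q(x_J,\mu+\zeta),x_I\bigr)\,\zeta^\kappa=0.$$
We have $\widetilde Q_j(x_J,\mu)=Q_j$. By the minimality of $|\kappa_0|$, the coefficient of $\zeta^{\kappa_0}$ on the left is $A_{\kappa_0}(Q_1,\dots,Q_r,x_I)$. So $A_{\kappa_0}$ is an annihilator.

Each monomial in $x_I$ that occurs in $A_{\kappa_0}$ is a product of at most $D$ of the $\mu_l$. Both bounds follow. ∎

**Proof of Theorem 3(b).** We hash exponents in the manner of Klivans & Spielman [KS01]. Put $D=(k\delta)^k$ and $N=(kdn)^k(ks+1)^{2D}$. Choose a prime $p$ with $nN<p\le2nN$. Note that $p>4^D>D^2\ge D\delta$. For $0\le e<p$, define $w^{(e)}\in\mathbb N^n$ by
$$w^{(e)}_i=e^{i-1}\bmod p.$$

Let $C$ be a nonzero composition, and let $T_1,\dots,T_r$ be a transcendence basis of its terms. These terms have at most $kd$ factors in total. So there are at most $(kd)^kn^k$ choices of $(Q_1,\dots,Q_r;I)$. For each choice, fix an annihilator from Lemma 14. To separate all of them, it suffices to have $w\cdot(\gamma-\gamma')\ne0$ for a list of at most $N$ pairs $\gamma\ne\gamma'$.

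For each pair, $\gamma-\gamma'$ is nonzero modulo $p$, since $p>D\delta$. Thus $\sum_i(\gamma_i-\gamma'_i)e^{i-1}$ is a nonzero polynomial in $e$ over $\mathbb F_p$, with fewer than $n$ roots. Fewer than $nN<p$ values of $e$ fail for some pair, so some $w^{(e)}$ separates all the chosen annihilators.

By Lemmas 12, 6 and 13, the set $\mathcal H(w^{(e)})$ contains a point where $C$ is nonzero. So $\bigcup_e\mathcal H(w^{(e)})$ is a hitting set. Its size is at most $p(dp+1)(d+1)^k=(nd)^{O(k)}(2ks)^{O(D)}$. ∎

## 5.2 Sums of univariates

Here the annihilators need not be sparse. We use Lemmas 10 and 11 with a different restriction, which keeps a few variables alive and fixes the others. First we need a fact about sums of univariates that holds in all characteristics.

**Lemma 15** *Let $f=(f_1,\dots,f_r)$ be sums of univariates in the variables $x_I$. For $U\subseteq I$, let $f|_U$ be obtained by setting the variables outside $U$ to zero. There is a set $U$ with $|U|\le r$ such that, for every $P\in\mathbb F[z_1,\dots,z_r]$, $P(f)\ne0$ implies $P(f|_U)\ne0$.*

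**Proof.** Write $f=f(0)+\sum_{i\in I}\varphi_i(x_i)$, where $\varphi_i\in\mathbb F[x_i]^r$ and $\varphi_i(0)=0$. Let $\mathfrak p_U=\{P:P(f|_U)=0\}$. This is a prime ideal of $\mathbb F[z_1,\dots,z_r]$, and enlarging $U$ can only shrink it.

Start from $U=\emptyset$, and add one index at a time as long as some index shrinks $\mathfrak p_U$ strictly. A chain of prime ideals in $\mathbb F[z_1,\dots,z_r]$ has at most $r$ strict inclusions. So we stop with $|U|\le r$ and $\mathfrak p_{U\cup\{i\}}=\mathfrak p_U$ for all $i\in I\setminus U$.

Let $P\in\mathfrak p_U$ and $i\in I\setminus U$, and write $P(z+\varphi_i(x_i))=\sum_eP_e(z)x_i^e$. Since $P\in\mathfrak p_{U\cup\{i\}}$, we have $\sum_eP_e(f|_U)x_i^e=0$. As $f|_U$ does not involve $x_i$, every $P_e$ lies in $\mathfrak p_U$. Hence the substitution $z\mapsto z+\varphi_i(x_i)$ maps the ideal $\mathfrak p_U\cdot\mathbb F[z,x_{I\setminus U}]$ into itself.

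Apply these substitutions to $P$ for all $i\in I\setminus U$, and then put $z=f|_U$. The result is $P(f)=0$. ∎

We use the generator of Shpilka & Volkovich [SV15]. Let $L_1,\dots,L_n$ be the univariate polynomials of degree $n-1$ with $L_i(a_i)=1$ and $L_i(a_j)=0$ for $j\ne i$. Define
$$\mathrm{SV}_l(\sigma,\tau)=\Bigl(\sum_{j=1}^lL_i(\sigma_j)\,\tau_j\Bigr)_{i\in[n]}.$$
Setting $\sigma_j=a_i$ turns the $j$-th summand into $\tau_j$ times the $i$-th unit vector. Thus $\mathrm{SV}_l$ specializes to any vector that has indeterminates in at most $l$ coordinates and zeros elsewhere. Also, $\mathrm{SV}_{l+l'}$ is the sum of $\mathrm{SV}_l$ and $\mathrm{SV}_{l'}$ on disjoint variables.

**Lemma 16** *Let $T_1,\dots,T_r$ be algebraically independent terms whose factors are sums of univariates. Choose $I\subseteq[n]$ of size $n-r$ such that $T_1,\dots,T_r,x_I$ are algebraically independent, and let $J=[n]\setminus I$. Put $E=\mathbb F(\sigma_1,\dots,\sigma_r,\tau_1,\dots,\tau_r)$ and $\rho=\mathrm{SV}_r(\sigma,\tau)\in E^n$. Then $T_1,\dots,T_r$ remain algebraically independent over $E$ after the substitution $x_I\mapsto\rho_I$.*

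**Proof.** Suppose not. The kernel of the substitution is the ideal of $E[x]$ generated by the $n-r$ polynomials $x_i-\rho_i$, $i\in I$. These polynomials, together with $T_1,\dots,T_r$, are algebraically independent over $E$.

So the last part of Lemma 10 gives a valuation $u$ of $E(x)$, trivial on $E(T_1,\dots,T_r)$, with $u(x_i-\rho_i)>0$ for all $i\in I$ and $u(x_j)<0$ for some $j$. Necessarily $j\in J$. By Lemma 8 over the base field $E$, followed by Lemma 11, there are a valuation $v$ and factors $Q_1,\dots,Q_r$ such that

- $v$ is trivial on $E$, and $v(x_i-\rho_i)>0$ for all $i\in I$;
- $v(x_j),v(Q_1),\dots,v(Q_r)$ are independent.

Write $Q_l=g_l(x_J)+f_l(x_I)$, where the $f_l$ are sums of univariates. The $r+1$ polynomials $x_j,g_1,\dots,g_r$ involve only the $r$ variables $x_J$. So $A(x_j,g_1,\dots,g_r)=0$ for some nonzero $A$ over $\mathbb F$. Expand
$$A(z_0,z_1-f_1,\dots,z_r-f_r)=\sum_{\alpha\in\mathbb N^{r+1}}P_\alpha(f_1,\dots,f_r)\,z^\alpha,$$
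where the $P_\alpha$ are polynomials over $\mathbb F$. The left side is a shift of $A$, so some $P_\alpha(f)$ is nonzero. Substituting $z_0=x_j$ and $z_l=Q_l$ gives
$$\sum_\alpha P_\alpha(f)\;x_j^{\alpha_0}Q_1^{\alpha_1}\cdots Q_r^{\alpha_r}=0.\tag{6}$$

Consider any $\alpha$ with $P_\alpha(f)\ne0$. By Lemma 15 and the specialization property of $\mathrm{SV}_r$, the polynomial $P_\alpha(f)$ is nonzero at $x_I=\rho_I$. Expand it in the differences $x_i-\rho_i$. The constant term is a nonzero element of $E$, and every other summand has positive value. Hence $v(P_\alpha(f))=0$.

By independence, the nonzero summands of (6) therefore have pairwise distinct values. They cannot add up to zero, a contradiction. ∎

**Proof of Theorem 3(c).** Let $C$ be a nonzero composition, and let $T_1,\dots,T_r$ be a transcendence basis of its terms. It extends to a transcendence basis of $\mathbb F(x)$ by $n-r$ of the variables, so a set $I$ as in Lemma 16 exists.

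By Lemmas 16 and 6, $C$ stays nonzero under $x_I\mapsto\rho_I$. It also stays nonzero if we then shift $x_J$ by $\rho_J$. Thus $C(\rho+x')\ne0$, where $x'$ has the indeterminates $x_J$ in the $r$ coordinates $J$ and zeros elsewhere.

The vector $\rho+x'$ is a specialization of $\mathrm{SV}_{2k}$. So $C(\mathrm{SV}_{2k})$ is a nonzero polynomial in $4k$ variables, with individual degrees at most $nd$. The image under $\mathrm{SV}_{2k}$ of a grid of side $nd+1$ is therefore a hitting set. ∎

# 6 Conclusion

A linear restriction preserves the algebraic independence of $k$ products as soon as it behaves well at infinity for every $k$ of their factors. This gives polynomial time blackbox tests for depth-4 circuits with bounded top and bottom fanin, over all fields.

The exponent $\delta^k$ in Theorem 1 comes entirely from Perron's bound. Can it be made polynomial in $k$ and $\delta$ in every characteristic? The factor $d^k$ also remains, even at depth 3.

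Lemma 12 holds for arbitrary factors. One would like to handle sparse factors of unbounded individual degree, which would settle all depth-4 circuits of bounded top fanin. Our approach would require control of the annihilators of $k$ sparse polynomials. For $k=2$ this already involves their resultants.

# A Refining a Valuation

**Proof of Lemma 8.** Let $\mathcal O=\{f:u(f)\ge0\}$ and $\mathfrak m=\{f:u(f)>0\}$. Write $\bar f$ for the image of $f\in\mathcal O$ in the residue field $\mathcal O/\mathfrak m$. Since $u$ is trivial on $L=E(t_1,\dots,t_m)$, the field $L$ embeds in $\mathcal O/\mathfrak m$.

Order $\mathbb Z^m$ lexicographically, and send each nonzero polynomial in $E[t_1,\dots,t_m]$ to its least exponent vector. This defines a valuation of $L$, trivial on $E$, under which the monomial $t^e$ has value $e$. By Theorem 7(ii), it extends to a valuation $\bar v$ of $\mathcal O/\mathfrak m$. Put
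$$\mathcal O'=\{f\in\mathcal O:\bar v(\bar f)\ge0\}.$$
This is a subring of $\mathcal O$ that contains $\mathfrak m$.

For every $f\in K^*$, either $f$ or $1/f$ lies in $\mathcal O'$. If $u(f)\ne0$, one of them lies in $\mathfrak m$. If $u(f)=0$, one of $\bar f$ and $1/\bar f$ has nonnegative $\bar v$-value. So $\mathcal O'$ is a valuation ring of $K$. Let $v$ be its valuation, so that $\mathcal O'=\{f:v(f)\ge0\}$. Then $v(f)=0$ exactly when $f$ is a unit of $\mathcal O'$, that is, when $u(f)=0$ and $\bar v(\bar f)=0$.

Property (i) follows at once. For (ii), if $u(f)<u(g)$ then $g/f\in\mathfrak m$. This is a non-unit of $\mathcal O'$, so $v(g/f)>0$.

For (iii), suppose $v(t^e\theta^{e_0})=0$ with $e\in\mathbb Z^m$ and $e_0\in\mathbb Z$. Then $0=u(t^e\theta^{e_0})=e_0\,u(\theta)$. Ordered groups have no torsion, so $e_0=0$. It follows that $e=\bar v(t^e)=0$. ∎

# B The Bose–Chowla Weights

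**Proof of Lemma 9.** For $D=1$, take $w_i=i$.

For $D\ge2$, choose a prime $q$ with $n\le q\le2n$, distinct elements $c_1,\dots,c_n\in\mathbb F_q$, and a generator $\xi$ of the multiplicative group of $\mathbb F_{q^D}$. The element $\xi$ has degree $D$ over $\mathbb F_q$, so $\xi+c_i\ne0$. Define $w_i\in\{0,\dots,q^D-2\}$ by $\xi^{w_i}=\xi+c_i$. Exhaustive search finds all of these in time $\mathrm{poly}(q^D)$.

Suppose $|\gamma|=|\gamma'|\le D$ and $w\cdot\gamma=w\cdot\gamma'$. Then $\xi$ is a root of
$$\prod_i(Z+c_i)^{\gamma_i}-\prod_i(Z+c_i)^{\gamma'_i}\in\mathbb F_q[Z].$$
Both products are monic of the same degree, which is at most $D$. Their difference thus has degree less than $D$, and must be zero. Unique factorization in $\mathbb F_q[Z]$ gives $\gamma=\gamma'$. ∎
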